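\documentclass{article}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sing}{sing\,supp}

\title{The Poisson relation for generic domains in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

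\begin{document}
\maketitle

\begin{abstract}
\noindent We study periodic orbits of the generalized billiard flow in bounded smooth domains of $\R^d$, with no convexity assumption. We prove that, for a generic domain, no periodic orbit contains both a straight segment and an arc gliding along the boundary. We also show that the remaining primitive periodic orbits are non-degenerate, and that the gliding ones are limits of reflecting rays. From these results we deduce that the Poisson relation is generically an equality: the positive singularities of the wave trace are exactly the periods of the flow. This was known for planar domains and for strictly convex domains. Our results hold in the sense of Baire, in the smooth and in the real-analytic category, and also in the sense of prevalence.
\end{abstract}

\section{Introduction}

The billiard in a bounded domain $\Omega\subset\R^d$ with smooth boundary $\Gamma$ is linked to the Dirichlet eigenvalues $\lambda_1^2\le\lambda_2^2\le\dots$ of the Laplacian by the wave trace
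\[
\sigma_\Omega(t)=\sum_{j\ge1}\cos(\lambda_jt).
\]
Singularities of waves travel along the generalized geodesics of R. Melrose and J. Sj\"ostrand \cite{MS}. These curves are straight in the interior, reflect when they hit $\Gamma$ transversally, and may glide along geodesics of $\Gamma$. The length spectrum $\cL_\Omega$ is the set of periods of the periodic ones, and the Poisson relation states that
\begin{equation}\label{poisson}
\sing\sigma_\Omega\subset\{0\}\cup\cL_\Omega\cup(-\cL_\Omega).
\end{equation}
It goes back to \cite{Ch,DG} for closed manifolds and to \cite{AM} for convex domains. The general case is in \cite{PS17}, and \cite{Ze} surveys its role in inverse spectral theory. To recover the length spectrum from the eigenvalues one needs equality in \eqref{poisson}, and there are two obstacles. Orbits with the same period may cancel each other. Moreover, the trace formula of V. Guillemin and R. Melrose \cite{GM} only covers orbits which meet the boundary transversally.

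\medskip\noindent
V. Petkov and L. Stojanov approached both obstacles through generic properties of billiards \cite{PS87a,PS87b,St87}. They proved that \eqref{poisson} is an equality for generic planar domains \cite{PS87a}, and Stojanov proved it for generic strictly convex domains in any dimension \cite{St90}; see \cite[Chapter 8]{PS17}. A non-convex domain may carry periodic orbits of \emph{mixed type}, which alternate between gliding arcs and broken rays. In the plane these orbits do not occur generically \cite{PS87a}; see \cite{HZ} for analytic domains. The planar case is special, since a gliding arc must begin and end at inflection points, and generically there are finitely many of them. For $d\ge3$ an orbit can leave the boundary along a family of asymptotic directions, and a dimension count predicts $(2d-6)$-parameter families of rays joining two such directions. Gliding arcs on scattering rays are studied in \cite[Chapter 9]{PS17} and \cite{St00}. To our knowledge, both the generic absence of mixed periodic orbits and the generic equality in \eqref{poisson} have remained open for non-convex domains in every dimension $d\ge3$.

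\medskip\noindent
In this paper we settle both questions. A property is called generic if it fails only on a negligible set of domains, in the sense of Notation \ref{generic}. In particular, it holds on a residual set in the $C^\infty$ topology, on a residual set of analytic domains, and on a prevalent set.

We take our strategy from the work of L. Baracco, O. Bernardi and J. P. Gaiv\~ao on symplectic billiards \cite{BBG}, which builds on \cite{St87}. One lists the distinct boundary points of a periodic orbit, writes the dynamics as equations on the jets of the boundary at these points, and exhibits more independent equations than unknowns. One also perturbs the boundary near points which the orbit visits only once, as in the Franks' lemma of \cite{BBG}. A gliding arc is not determined by finitely many jets, so we need the two tools together. Each arc adds at most $2d-4$ degrees of freedom to the jet equations, and a perturbation near a single point of the arc removes $2d-4$.

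\medskip\noindent
Section \ref{sec:def} collects the definitions and the published results that we use. The count just described is carried out in Section \ref{sec:position}.

\begin{theoremA}
$(a)$ In a generic domain of $\R^d$, $d\ge2$, no periodic generalized geodesic contains both a straight segment and a gliding arc.\\
$(b)$ In a generic domain, every periodic generalized geodesic is either a reflecting ray which meets the boundary only transversally, or a closed geodesic of the boundary with positive normal curvature.
\end{theoremA}

\noindent See Theorems \ref{mixed} and \ref{tangent}. Section \ref{sec:nondeg} deals with the two kinds of orbits which remain.

\begin{theoremB}
$(a)$ In a generic domain, all periodic reflecting rays and all primitive closed gliding geodesics are non-degenerate.\\
$(b)$ In a generic domain, a periodic reflecting ray shares none of its periods with another periodic generalized geodesic.
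\end{theoremB}

\noindent See Theorems \ref{nondeg} and \ref{periods}. In the sense of Baire, the statements which involve only reflecting rays are due to Petkov and Stojanov \cite[Chapter 6]{PS17}, and the non-degeneracy of closed geodesics is due to Stojanov \cite{St90}. We include short proofs, which give our stronger form of genericity.

\medskip\noindent
Closed gliding geodesics are not covered by the formula of \cite{GM}. In Section \ref{sec:creeping} we reach them by approximation.

\begin{theoremC}
The length of a non-degenerate primitive closed geodesic of the boundary with positive normal curvature is a limit of periods of reflecting rays.
\end{theoremC}

\noindent This is Theorem \ref{creeping}. For strictly convex domains it goes back to A. Magnuson \cite{Ma}; see \cite[Chapter 8]{PS17}. Here the boundary may be saddle-shaped along the geodesic. In Section \ref{sec:poisson} we combine the previous results and obtain the main one.

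\begin{theoremD}
For a generic bounded smooth domain $\Omega\subset\R^d$, $d\ge2$,
\[
\sing\sigma_\Omega=\{0\}\cup\cL_\Omega\cup(-\cL_\Omega).
\]
The isolated points of $\cL_\Omega$ are the periods of the reflecting rays, and the other points are the periods of the closed gliding geodesics.
\end{theoremD}

\noindent See Theorem \ref{main}. Thus one can hear the length spectrum of a generic domain, whatever its dimension and topology.

\section{Generalized billiards and the wave trace}\label{sec:def}

Fix $d\ge2$ and a closed ball $\B\subset\R^d$. Let $\cS$ be the set of $f\in C^\infty(\B)$ such that $f<0$ on $\partial\B$, zero is a regular value of $f$, and $\Omega=\Omega_f:=\{f>0\}$ is non-empty and connected. This set is open in $C^\infty(\B)$, and every bounded smooth domain is of the form $\Omega_f$ if $\B$ is large enough.

We write $\Gamma=\{f=0\}$ for the boundary and $\nu=\nabla f/|\nabla f|$ for the inner normal. The unit tangent bundle $S\Gamma\subset\R^{2d}$ has dimension $2d-3$. The normal curvature at $(x,u)\in S\Gamma$ is
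\[
\kappa(x,u)=-\frac{D^2f(x)(u,u)}{|\nabla f(x)|},
\]
so that $\kappa>0$ for a ball. Geodesics of $\Gamma$ solve $\ddot x=\kappa\nu$, that is,
\begin{equation}\label{ode}
\ddot x=-\frac{D^2f(x)(\dot x,\dot x)}{|\nabla f(x)|^2}\,\nabla f(x).
\end{equation}
This equation makes sense wherever $\nabla f\ne0$. We denote by $G^t_f$ its local flow in $\R^{2d}$. On $S\Gamma$ it is the geodesic flow, with generator $X(x,u)=(u,\kappa\nu)$. A \emph{gliding arc} is a unit speed geodesic arc of $\Gamma$ along which $\kappa\ge0$.

We say that $f$ is of \emph{finite type} if no line has contact of infinite order with $\Gamma$. The phase space $\mathcal P$ is the compact space obtained from $\overline\Omega\times\mathbb S^{d-1}$ by identifying each velocity at a boundary point with its mirror image. We only need generalized geodesics for $f$ of finite type, where they are described by the next proposition. See \cite{MS} and \cite[Section 24.3]{Ho} for the proofs.

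\begin{proposition}\label{flow}
Let $f\in\cS$ be of finite type.
\begin{enumerate}
\item The generalized geodesics are the projections to $\overline\Omega$ of the orbits of a continuous flow on $\mathcal P$. Reversing time takes generalized geodesics to generalized geodesics.
\item On a compact time interval, a generalized geodesic is a finite concatenation of straight segments in $\overline\Omega$ and gliding arcs. Its velocity is continuous except at transversal reflections, where the usual reflection law holds.
\item Billiard trajectories which meet $\Gamma$ only transversally, and geodesics of $\Gamma$ along which $\kappa>0$, are generalized geodesics.
\end{enumerate}
\end{proposition}

\noindent We identify periodic generalized geodesics which differ by a shift or a reversal of time. A period need not be minimal, and we say \emph{primitive} when it is. The set of all periods is $\cL_\Omega\subset(0,\infty)$.

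\begin{definition}
A periodic generalized geodesic is \emph{mixed} if it contains both a straight segment and a gliding arc. It is \emph{gliding} if it is a closed geodesic of $\Gamma$, and \emph{strictly gliding} if moreover $\kappa>0$ along it. In the remaining case it is a closed polygon. It is then an \emph{ordinary ray} if it meets $\Gamma$ only at transversal reflections, and a \emph{tangent ray} otherwise.
\end{definition}

\noindent An ordinary ray with a given period is \emph{non-degenerate} if $1$ is not an eigenvalue of the linearized Poincar\'e map of the billiard over that period. For a closed geodesic we use the Poincar\'e map of the geodesic flow of $\Gamma$ instead. Equivalently, a closed geodesic of length $\ell$ through $z\in S\Gamma$ is non-degenerate if and only if the map
\begin{equation}\label{onto}
T_zS\Gamma\times\R\to T_zS\Gamma,\qquad (w,c)\mapsto DG_f^\ell(z)w-w+cX(z)
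\end{equation}
is onto. All the analysis that we use is contained in the following statement. See \cite[Chapter 3]{PS17} for $(a)$, and \cite{GM}, \cite[Chapter 4]{PS17} for $(b)$.

\begin{theorem}\label{trace}
$(a)$ The inclusion \eqref{poisson} holds for every bounded smooth domain.\\
$(b)$ Let $T$ be an isolated point of $\cL_\Omega$. Assume that exactly one periodic generalized geodesic has period $T$, and that it is an ordinary ray, non-degenerate for this period. Then $T\in\sing\sigma_\Omega$.
\end{theorem}

\begin{notation}\label{generic}
Let $V_m$ be the space of polynomials on $\R^d$ of degree at most $m$. A closed set $C\subset C^\infty(\B)$ is \emph{thin} if there is $m$ such that, for every $f$, the set $\{p\in V_m: f+p\in C\}$ has Lebesgue measure zero. A set is \emph{negligible} if it is contained in a countable union of thin sets. A property is \emph{generic} if it holds for all $f\in\cS$ outside a negligible set.
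\end{notation}

\begin{remark}
A thin set is nowhere dense, so a negligible set is meagre. It is also shy, that is, its complement is prevalent \cite{HSY}. The same holds for its intersection with any Banach space which contains the polynomials and embeds continuously in $C^\infty(\B)$. An example is the space of real functions with a bounded holomorphic extension to a fixed bounded complex neighbourhood of $\B$.

A generic property of $\Omega_f$ is also residual in the usual space of domains, whose charts are given by normal graphs of small functions $h\in C^\infty(\Gamma)$. Indeed, let $f_0$ define $\Omega$ and equal the signed distance near $\Gamma$. Let $\pi$ be the nearest point projection to $\Gamma$, let $\chi$ be a cut-off equal to $1$ near $\Gamma$, and put $f_h=f_0-\chi\cdot(h\circ\pi)$. Then $(h,w)\mapsto e^wf_h$, with $w\in C^\infty(\B)$, is a homeomorphism onto an open subset of $\cS$. The domain depends only on $h$, so the claim follows from the Kuratowski--Ulam theorem.
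\end{remark}

\noindent In place of the Multijet Transversality Theorem we use the following form of parametric transversality. A map is called smooth if its iterated directional derivatives exist and are jointly continuous. All the maps below are built from finitely many derivatives of $f$ and from $G^t_f$, so they are smooth.

\begin{lemma}\label{sard}
Let $Z$ be a finite-dimensional manifold and $\cB\subset Z\times\cS$. Assume that every $(z_0,f_0)\in\cB$ has a neighbourhood $W$ with a smooth map $F:W\to\R^N$ such that:
\begin{enumerate}
\item[$(i)$] $DF(z_0,f_0)$ is onto;
\item[$(ii)$] $F=0$ on $\cB\cap W$;
\item[$(iii)$] the partial derivative $D_zF$ is not onto at any point of $\cB\cap W$.
\end{enumerate}
Then the projection of $\cB$ to $\cS$ is negligible. Condition $(iii)$ is automatic if $N>\dim Z$.
\end{lemma}

\begin{proof}
Polynomials are dense in $C^\infty(\B)$, so the restriction of $DF(z_0,f_0)$ to $T_{z_0}Z\times V_m$ is onto for some $m$. Shrinking $W$, we may assume this at every point of $W$. Choose a compact neighbourhood $K$ of $z_0$ and a closed neighbourhood $U$ of $f_0$ with $K\times U\subset W$. Let $C$ be the set of $f\in U$ for which there is $z\in K$ with $F(z,f)=0$ and $D_zF(z,f)$ not onto. Then $C$ is closed and contains the projection of $\cB\cap(K\times U)$.

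For any $f$, the zeros of $(z,p)\mapsto F(z,f+p)$, $p\in V_m$, form a smooth manifold. Every $p$ with $f+p\in C$ is a critical value of the projection of this manifold to $V_m$. By Sard's theorem, $C$ is thin. Finally, $Z\times\cS$ is second countable, so countably many sets $K\times U$ cover $\cB$.
\end{proof}

\section{Generic position of periodic generalized geodesics}\label{sec:position}

In this section we prove the two parts of Theorem A.

\begin{theorem}\label{mixed}
A generic $f\in\cS$ is of finite type and has no mixed periodic generalized geodesic.
\end{theorem}

\begin{theorem}\label{tangent}
A generic $f\in\cS$ has no tangent periodic ray, and all its gliding periodic generalized geodesics are strictly gliding.
\end{theorem}

\noindent We first fix the equations that we use at boundary points. Let $Z_s$ be the manifold of $s$-tuples $x=(x_1,\dots,x_s)$ of distinct points in the interior of $\B$, and put
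\[
e_{ab}=\frac{x_b-x_a}{|x_b-x_a|}.
\]
Suppose that an orbit comes from $x_b$, reflects transversally at $x_a$ and goes to $x_c$, where $b=c$ is allowed. Then $e_{ab}+e_{ac}\ne0$ and
\begin{equation}\label{R}
f(x_a)=0,\qquad df(x_a)=0\ \text{ on }\ (e_{ab}+e_{ac})^\perp .
\end{equation}
In a local smooth basis of this hyperplane, these are $d$ equations. If instead the segment from $x_a$ to $x_b$ is tangent to $\Gamma$ at $x_a$, we have the $2$ equations
\begin{equation}\label{T}
f(x_a)=0,\qquad df(x_a)\,e_{ab}=0.
\end{equation}
Each of these systems consists of independent linear conditions on the $1$-jet of $f$ at $x_a$. Jets at distinct points can be prescribed independently. Hence, if we impose \emph{one} such system at each point, the derivative of the resulting equations with respect to $f$ is onto. When an orbit visits a point several times, we keep one visit and discard the equations of the others.

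The \emph{type} of a configuration is the finite list of discrete data used to write its equations. There are countably many types, so we may always treat one type at a time.

\medskip\noindent
Gliding arcs are handled by the next lemma. Like Franks' lemma \cite[Section 5]{BBG}, it obtains a full set of variations from a localized perturbation, but it acts on the orbit rather than on its linearization. Perturbations of a hypersurface along a geodesic were used in \cite{St90,ST}.

\begin{lemma}\label{steer}
Let $\beta:[0,\ell]\to\Gamma$ be a unit speed geodesic. Let $t_0\in(0,\ell)$ be such that $\kappa>0$ at time $t_0$ and $\beta(t)\ne\beta(t_0)$ for $t\ne t_0$. For every sufficiently small neighbourhood $U$ of $\beta(t_0)$ in $\R^d$, the linear map
\[
C_c^\infty(U)\ni\phi\ \longmapsto\ \frac{d}{d\varepsilon}\Big|_{\varepsilon=0}G^\ell_{f+\varepsilon\phi}\big(\beta(0),\dot\beta(0)\big)
\]
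is onto the tangent space of $S\Gamma$ at $(\beta(\ell),\dot\beta(\ell))$.
\end{lemma}

\begin{proof}
It is enough to consider arbitrarily small balls $U$. We may thus assume that $U$ meets $\beta$ in a short embedded arc $\beta(I)$, away from the endpoints, along which $\kappa>0$. Let $\beta_\varepsilon$ be the solution of \eqref{ode} for $f+\varepsilon\phi$ with the initial data of $\beta$. It is a unit speed geodesic of $\{f+\varepsilon\phi=0\}$, and this hypersurface agrees with $\Gamma$ near both endpoints. So the map takes values in the tangent space of $S\Gamma$.

Put $Y=\partial_\varepsilon\beta_\varepsilon|_{\varepsilon=0}$ and $\lambda=\kappa/|\nabla f|$, so that $\ddot\beta=\lambda\nabla f$. Differentiating $(f+\varepsilon\phi)(\beta_\varepsilon)=0$ and $|\dot\beta_\varepsilon|=1$, we get
\[
df(Y)=-\phi(\beta),\qquad \langle\dot Y,\dot\beta\rangle=0 .
\]
Since $Y(0)=0$, it follows that
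\[
\langle Y(\ell),\dot\beta(\ell)\rangle=\int_0^\ell\langle Y,\ddot\beta\rangle\,dt=-\int_I\lambda\,\phi(\beta)\,dt,
\]
which is non-zero for a suitable $\phi$. It remains to show that the image contains the hyperplane $\langle Y(\ell),\dot\beta(\ell)\rangle=0$. This hyperplane consists of the final data of the Jacobi fields orthogonal to $\dot\beta$.

Let $\phi$ vanish along $\beta$, so that $Y$ is tangent to $\Gamma$. We differentiate the equation $\ddot\beta_\varepsilon=\lambda_\varepsilon\nabla(f+\varepsilon\phi)(\beta_\varepsilon)$ and take the components tangent to $\Gamma$:
\[
\big(\ddot Y-\lambda\,D^2f\,Y\big)^\top=\lambda\,(\nabla\phi)^\top .
\]
By the Gauss equation, the left side is the Jacobi operator $\mathcal JY=Y''+R(Y,\dot\beta)\dot\beta$ of $\Gamma$, where primes denote covariant derivatives.

Given a Jacobi field $J$ orthogonal to $\dot\beta$, choose a function $\chi(t)$ equal to $0$ before, and to $1$ after, a compact subinterval of $I$. The field
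\[
\mathcal J(\chi J)=\ddot\chi J+2\dot\chi J'
\]
is tangent to $\Gamma$, orthogonal to $\dot\beta$, and compactly supported in $I$. Since $\lambda>0$ on $I$, it equals $\lambda\nabla\phi$ along $\beta$ for some $\phi\in C^\infty_c(U)$ which vanishes on $\beta$. For this $\phi$ we have $Y=\chi J$, by uniqueness for linear differential equations. Hence $Y=J$ near $t=\ell$.
\end{proof}

\noindent To apply the lemma to several arcs at once, we need points which belong to only one of them.

\begin{lemma}\label{private}
Let $f$ be of finite type and $E\subset\R^d$ a finite set. Let $\beta_1,\dots,\beta_k$ be compact gliding arcs such that, at any two distinct passages through the same point, the velocities are linearly independent. Then each $\beta_j$ has an interior point outside $E$ at which $\kappa>0$ and through which there is no other passage of any of the arcs. The same is true for a primitive closed gliding geodesic.
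\end{lemma}

\noindent We call such a point \emph{private}.

\begin{proof}
The arcs are immersed and their velocities at a common point are independent. So the pairs of distinct passages through a common point are isolated and do not accumulate on the diagonal. By compactness they are finite in number, and so are the passages through $E$. If $\kappa$ vanished on a time interval, the arc would contain a straight segment lying in $\Gamma$, contrary to the finite type assumption. Hence $\kappa>0$ on a dense open set of times, and the claim follows.

A primitive closed geodesic, parametrized by a circle, satisfies the hypothesis on velocities. Equal velocities would give a smaller period, and opposite velocities would force the velocity to vanish halfway between the two passages.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
If a line through $x$ with direction $u$ has contact of infinite order at $x$, then
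\[
D^jf(x)(u,\dots,u)=0,\qquad j=0,\dots,2d-1 .
\]
These are $2d$ independent conditions on the jet of $f$, while $(x,u)$ ranges over a manifold of dimension $2d-1$. By Lemma \ref{sard}, a generic $f$ is of finite type.

Now let $f$ be of finite type and let $\gamma$ be a mixed periodic generalized geodesic. By Proposition \ref{flow}, over a primitive period $\gamma$ is a cyclic sequence of maximal straight segments and maximal gliding arcs. Each arc is preceded and followed by a segment, to which it is tangent.

\emph{The unknowns.} Let $x_1,\dots,x_s$ be the distinct endpoints of the segments, which we call vertices. Let $r$ be the number of vertices at which $\gamma$ has at least one transversal reflection, and let $q=s-r$. Let $\beta_1,\dots,\beta_k$ be the maximal gliding arcs, where we keep only one copy of an arc which is travelled in both directions. Let $\ell_1,\dots,\ell_k$ be their lengths. Each of the $q$ vertices without reflections is an endpoint of one of these arcs, so
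\begin{equation}\label{q}
q\le2k .
\end{equation}
The unknown is $z=(x,\ell)\in Z:=Z_s\times(0,\infty)^k$, and $\dim Z=ds+k$.

\emph{Private points.} Suppose that $\gamma(t_1)=\gamma(t_2)$ are two passages of the arcs $\beta_j$ with parallel velocities. If the velocities are equal, then $t_2-t_1$ is a multiple of the primitive period, so the two passages are the same. If they are opposite, then $\gamma(t_1+t)=\gamma(t_2-t)$ for all $t$, and the two maximal arcs are reverses of each other. By our choice they are then the same arc, whose velocity would have to vanish at time $(t_1+t_2)/2$. This is impossible. So Lemma \ref{private} applies, with $E$ the set of vertices, and each $\beta_j$ has a private point.

\emph{The equations.} We impose the following.
\begin{enumerate}
\item At each of the $r$ vertices with a reflection, the system \eqref{R} for one reflection. This gives $dr$ equations.
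\item At each of the other $q$ vertices, the system \eqref{T} for one adjacent segment. This gives $2q$ equations.
\item Let $\beta_1$ begin at $x_a$, after a segment coming from $x_b$. Then $\kappa(x_a,e_{ba})\ge0$ because $\beta_1$ is gliding, and $\kappa(x_a,e_{ba})\le0$ because $f\ge0$ on the segment. This gives the single equation
\[
D^2f(x_a)(e_{ba},e_{ba})=0 .
\]
\item Let $\beta_j$ begin at $x_a$ after a segment coming from $x_b$, and end at $x_{a'}$ before a segment going to $x_{b'}$. Then
\begin{equation}\label{G}
G^{\ell_j}_f(x_a,e_{ba})-(x_{a'},e_{a'b'})=0 .
\end{equation}
\end{enumerate}
The type consists of $s$, $k$ and the indices which occur in these equations. Let $\cB\subset Z\times\cS$ be the set of all $(z,f)$ obtained in this way from mixed orbits of a given type, and fix $(z_0,f_0)\in\cB$. We compose the left side of \eqref{G} with the orthogonal projection $\Pi_j$ of $\R^{2d}$ onto the tangent space of $S\Gamma$ at the end of $\beta_j$. This projection is computed for $(z_0,f_0)$ and then kept fixed. Each arc now contributes $2d-3$ equations.

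The four groups define a smooth map $F$ near $(z_0,f_0)$ which vanishes on $\cB$. It has
\[
N=dr+2q+1+(2d-3)k
\]
components. By \eqref{q},
\[
N-\dim Z=1+(d-2)(2k-q)\ge1 .
\]

\emph{Independence.} The first three groups are independent linear conditions on the $2$-jets of $f$ at the vertices, so their derivative with respect to $f$ is onto. Choose disjoint small balls $U_j$ around the private points, such that $U_j$ contains no vertex and meets no arc other than $\beta_j$. A perturbation of $f_0$ supported in $U_j$ changes neither the first three groups nor the equations of the other arcs. A straight segment of the orbit may meet $U_j$, but this is irrelevant, since segments enter $F$ only through their endpoints. By Lemma \ref{steer}, these perturbations give every variation of the $2d-3$ equations of $\beta_j$. Hence $DF(z_0,f_0)$ is onto.

By Lemma \ref{sard}, the projection of $\cB$ is negligible. Taking the union over all types completes the proof.
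\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
We may assume that $f$ is of finite type. Consider a tangent periodic ray. One of its sides touches $\Gamma$ at an interior point $x_1$. Let $x_1,\dots,x_s$ be the distinct points among $x_1$ and the reflection points, and let $x_b$, $x_c$ be the ends of that side. We impose \eqref{R} once at each reflection point, and \eqref{T} at $x_1$ if $x_1$ is not a reflection point. We add the $d-1$ equations which say that $x_1$ lies on the line through $x_b$ and $x_c$. These last equations do not involve $f$, and their derivative with respect to $x_1$ is onto. So the derivative of the whole system is onto. The number of equations is $ds+d-1$ if $x_1$ is a reflection point, and $ds+1$ if it is not. Both exceed $\dim Z_s=ds$, and Lemma \ref{sard} applies.

Consider now a primitive closed gliding geodesic of length $\ell$ on which $\kappa$ vanishes at some $(x,u)$. Since $\kappa\ge0$, its derivative along the geodesic vanishes there too. The acceleration $\kappa\nu$ is zero at that point, so this derivative equals $-D^3f(x)(u,u,u)/|\nabla f(x)|$. Therefore
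\[
D^jf(x)(u,\dots,u)=0\quad(j=0,1,2,3),\qquad \Pi\big(G_f^\ell(x,u)-(x,u)\big)=0,
\]
where $\Pi$ is a fixed projection as in the previous proof. These are $2d+1$ equations in the $2d$ unknowns $(x,u,\ell)$, $|u|=1$. The first four are independent conditions on the jet of $f$ at $x$. The others can be varied freely, without changing that jet, by Lemma \ref{steer} at a private point different from $x$. Lemma \ref{sard} applies again.
\end{proof}

\section{Generic non-degeneracy of periodic generalized geodesics}\label{sec:nondeg}

This section contains the proof of Theorem B. Throughout, we may assume that $f$ is of finite type.

\begin{theorem}\label{nondeg}
For a generic $f\in\cS$, every ordinary periodic ray is non-degenerate for each of its periods, and every primitive strictly gliding closed geodesic is non-degenerate.
\end{theorem}

\begin{proof}
For rays we follow the argument of \cite[Section 4]{BBG}; see also \cite{PS87b}. Let $y_1,\dots,y_n$ be the successive reflection points over the given period. They are taken, possibly with repetitions, from distinct points $x_1,\dots,x_s$. The ray is a critical point on $\Gamma^n$ of the perimeter $P(y)=\sum_i|y_{i+1}-y_i|$, where $y_{n+1}=y_1$. Thus
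\[
\nabla_{y_i}P=\mu_i\nabla f(y_i),\qquad \mu_i:=\frac{\langle\nabla_{y_i}P,\nabla f(y_i)\rangle}{|\nabla f(y_i)|^2},
\]
and $\mu_i\ne0$ because the reflections are transversal. The Hessian of $P$ on $\Gamma^n$ is the quadratic form
\[
H=D^2P-\bigoplus_i\mu_iD^2f(y_i)\qquad\text{on }\ \bigoplus_i\ker df(y_i).
\]
Its kernel consists of the periodic solutions of the linearized billiard equations. So the ray is degenerate if and only if $\det H=0$, the determinant being taken in an orthonormal basis. These formulas define $\mu_i$ and $H$ for all nearby $(x,f)$. Put
\[
g(x,f,t)=\det\Big(H-t\bigoplus_i\mu_i\,\mathrm{Id}\Big).
\]
This is a polynomial in $t$ with leading coefficient $\prod_i(-\mu_i)^{d-1}\ne0$. For a degenerate ray there is therefore $j\ge0$ such that $\partial_t^jg=0$ and $\partial_t^{j+1}g\ne0$ at $t=0$. We include $j$ in the type.

We impose \eqref{R} once at each $x_a$, together with $\partial_t^jg(x,f,0)=0$. Let $\phi(y)=|y-x_a|^2/2$ near each $x_a$. Adding $\varepsilon\phi$ to $f$ leaves the equations \eqref{R} unchanged and replaces $t$ by $t+\varepsilon$ in $g$. Hence the derivative of these $ds+1$ equations is onto, and Lemma \ref{sard} applies with $Z=Z_s$.

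For a primitive strictly gliding closed geodesic we use the unknown $z=(x,u,\ell)$, $|u|=1$, and the equations
\begin{equation}\label{C}
f(x)=0,\qquad df(x)u=0,\qquad \Pi\big(G_f^\ell(x,u)-(x,u)\big)=0 .
\end{equation}
Their derivative with respect to $f$ is onto, by Lemmas \ref{steer} and \ref{private}. The first two equations define $S\Gamma$ regularly. On the kernel of their $z$-derivative, the $z$-derivative of the third is the composition of \eqref{onto} with $\Pi$. If the geodesic is degenerate, this composition has rank less than $2d-3$. So condition $(iii)$ of Lemma \ref{sard} holds on the set of degenerate geodesics, and the lemma applies.
\end{proof}

\begin{theorem}\label{periods}
For a generic $f\in\cS$, no period of an ordinary ray is a period of a different ordinary ray or of a strictly gliding closed geodesic.
\end{theorem}

\begin{proof}
We must exclude a relation $m_1L_1=m_2L_2$ between the primitive lengths, where $m_1,m_2$ are positive integers which we include in the type.

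Suppose first that both orbits are ordinary rays, and let $x_1,\dots,x_s$ be the distinct reflection points of their union. The rays have no side in common, since a side determines the ray. Hence
\[
m_1L_1-m_2L_2=\Lambda(x):=\sum_{a<b}c_{ab}|x_a-x_b|,
\]
with integers $c_{ab}$ which are not all zero. The function $\Lambda$ is analytic on the connected manifold $Z_s$. It is not identically zero: if $c_{ab}\ne0$, it does not extend smoothly to $x_a=x_b$ when the other points are kept fixed and distinct. So at each zero of $\Lambda$ there is a multi-index $\alpha$ with $\partial^\alpha\Lambda=0$ and $d(\partial^\alpha\Lambda)\ne0$. We include $\alpha$ in the type, and we impose \eqref{R} once at each $x_a$, together with $\partial^\alpha\Lambda(x)=0$. The last equation does not involve $f$. So the derivative of these $ds+1$ equations is onto, and Lemma \ref{sard} applies.

Suppose now that the second orbit is a strictly gliding closed geodesic of primitive length $\ell$. Let $x_1,\dots,x_s$ be the distinct reflection points of the ray. Choose a point $(y,u)$ of the geodesic such that $y$ is none of the $x_a$ and some coordinate $y^i$ equals a rational number $c$. We include $(i,c)$ in the type. The unknown $(x,y,u,\ell)$ has dimension $ds+2d$. We impose \eqref{R} once at each $x_a$, the system \eqref{C} at $(y,u,\ell)$, and
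\[
y^i=c,\qquad m_1L_1(x)=m_2\ell .
\]
There are $ds+2d+1$ equations. The last two do not involve $f$, and their derivative with respect to $(y^i,\ell)$ is onto. The derivative of the others with respect to $f$ is onto: we use the jets at $x_1,\dots,x_s,y$ and a private point of the geodesic different from these points. Lemma \ref{sard} concludes the proof.
\end{proof}

\section{Reflecting rays near closed gliding geodesics}\label{sec:creeping}

The next result involves no genericity, and it requires convexity only in the direction of the geodesic. Its proof ends with the classical argument of Birkhoff and Lewis \cite{BL}.

\begin{theorem}\label{creeping}
Let $f\in\cS$, and let $\gamma$ be a non-degenerate primitive closed geodesic of $\Gamma$ of length $L$, along which $\kappa>0$. For every large $n$ there is an ordinary periodic ray with $n$ reflections and length $L_n$, and $L_n\to L$.
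\end{theorem}

\begin{proof}
Let $C\subset S\Gamma$ be the closed orbit corresponding to $\gamma$. We work in a neighbourhood of $C$ where $\kappa$ is bounded below by a positive constant.

\emph{The billiard map near $C$.} For $z=(x,u)\in S\Gamma$ and small $\theta$, put $v=u\cos\theta+\nu(x)\sin\theta$. The function
\[
t^{-1}f(x+tv)=|\nabla f(x)|\Big(\sin\theta-\frac{\kappa t}{2}\Big)+O(t^2+|t\theta|)
\]
is smooth across $t=0$. By the implicit function theorem it has a unique small zero
\[
t(z,\theta)=\frac{2\theta}{\kappa(z)}+O(\theta^2),
\]
which depends smoothly on $(z,\theta)$. For $\theta>0$, the open chord from $x$ to $x'=x+tv$ lies in $\Omega$. Write the reflected velocity at $x'$ as $u'\cos\theta'+\nu(x')\sin\theta'$. Then
\[
\sin\theta'=-\langle v,\nu(x')\rangle=-\theta+\kappa t+O(\theta^2)=\theta+O(\theta^2),
\]
and
\[
u'\cos\theta'=v+\nu(x')\sin\theta'=u+2\theta\,\nu(x)+O(\theta^2).
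\]
So the billiard map $B(z,\theta)=(z',\theta')$ is smooth across $\theta=0$, and
\[
z'=z+\frac{2\theta}{\kappa(z)}X(z)+O(\theta^2),\qquad \theta'=\theta+a(z)\theta^2+O(\theta^3)
\]
for some smooth function $a$.

\emph{The limit of $B^n$.} In the variable $y=\theta/\varepsilon$, the map $B$ is smooth in $(\varepsilon,z,y)$ and equals $\mathrm{id}+\varepsilon\,\Xi+O(\varepsilon^2)$, where
\[
\Xi=\frac{2y}{\kappa}X+a\,y^2\,\partial_y .
\]
Take $\varepsilon=1/n$. We apply the convergence theorem for Euler's method to $\Xi$ and to its variational equation. It shows that $B^n$, in the variables $(z,y)$, converges in $C^1$ to the time-one map of $\Xi$, near any compact set of points whose orbits are defined up to time one. The intermediate iterates converge uniformly to the corresponding points of these orbits.

Along an orbit of $\Xi$ starting at $(z,y_0)$, with $y_0>0$, the first component follows the geodesic of $z$ with speed $2y/\kappa$. In terms of the arc length $s$ we have $dy/ds=a\kappa y/2$. Hence $y=y_0\,w(z,s)$, where $w$ is smooth, positive and independent of $y_0$. The orbit covers the length $\tau$ in time one exactly when
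\[
y_0=\eta(z,\tau):=\int_0^\tau\frac{\kappa(G_f^sz)}{2w(z,s)}\,ds .
\]
Let $b_n(z,\tau)$ be the $S\Gamma$-component of $B^n\big(z,\eta(z,\tau)/n\big)$. We have shown that $b_n(z,\tau)\to G_f^\tau(z)$ in $C^1$ on a neighbourhood of $C\times\{L\}$.

\emph{Closing the orbit.} Since \eqref{onto} is onto, the map $(z,\tau)\mapsto(z,G_f^\tau z)$ is transverse to the diagonal along the circle $C\times\{L\}$. This circle is thus a component of the preimage of the diagonal. Consequently, for large $n$, the set $\{b_n(z,\tau)=z\}$ contains a circle which tends to $C\times\{L\}$ in $C^1$. This gives a loop $(z_n,\theta_n)$, parametrized by $C$, such that
\[
B^n(z_n,\theta_n)=(z_n,\theta_n'),
\]
where $\theta_n$ and $\theta_n'$ are small and positive.

Let $\alpha=\langle u,dx\rangle$ be the Liouville form of $S\Gamma$. From $dt=\langle v,dx'-dx\rangle$ we get
\[
B^*(\cos\theta\;\alpha)-\cos\theta\;\alpha=dt .
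\]
Summing over $n$ iterates and integrating along the loop, we obtain
\[
\oint(\cos\theta_n'-\cos\theta_n)\,z_n^*\alpha=0 .
\]
Since $\alpha(X)=1$ and $z_n$ is $C^1$-close to the inclusion of $C$, the form $z_n^*\alpha$ does not vanish. Hence $\theta_n'=\theta_n$ at some point of the loop. This point is fixed by $B^n$ and gives an ordinary periodic ray with $n$ reflections. Its length is the sum of the $n$ values of $t$ along the orbit. Up to an error tending to zero, this is the integral of $2y/\kappa$ along an orbit of $\Xi$ up to time one, which equals $\tau$. Since $\tau\to L$, the proof is complete.
\end{proof}

\section{The Poisson relation for generic domains}\label{sec:poisson}

We can now prove Theorem D.

\begin{theorem}\label{main}
For a generic $f\in\cS$, the domain $\Omega=\Omega_f$ satisfies
\[
\sing\sigma_\Omega=\{0\}\cup\cL_\Omega\cup(-\cL_\Omega).
\]
A point of $\cL_\Omega$ is isolated if it is a period of an ordinary ray. Otherwise it is a period of a strictly gliding closed geodesic, and it is not isolated.
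\end{theorem}

\begin{proof}
Let $f$ satisfy the conclusions of Theorems \ref{mixed}, \ref{tangent}, \ref{nondeg} and \ref{periods}. Then every periodic generalized geodesic is either an ordinary ray or strictly gliding. One inclusion is Theorem \ref{trace}$(a)$. The distribution $\sigma_\Omega$ is even, and it is singular at $0$ by Weyl's law. So it remains to consider the points $T\in\cL_\Omega$.

Let $T$ be a period of an ordinary ray $\gamma$. By Theorem \ref{periods}, $\gamma$ is the only periodic generalized geodesic with period $T$. We claim that $T$ is isolated in $\cL_\Omega$. Let $p_i\in\mathcal P$ be periodic points with periods $T_i\to T$. Passing to a subsequence, we may assume that $p_i\to p$. By the continuity of the flow, $p$ has period $T$, so it lies on $\gamma$, with one of the two orientations. Near an ordinary ray the generalized flow is the usual billiard flow. Hence the orbit of $p_i$ gives a fixed point of the Poincar\'e map of $\gamma$ over the period $T$, and these fixed points converge to the one given by $\gamma$. The latter is non-degenerate, so it is isolated. Thus $p_i$ lies on $\gamma$ and $T_i=T$ for large $i$, which proves the claim. By Theorem \ref{trace}$(b)$, $T\in\sing\sigma_\Omega$.

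Let now $T=mL$, where $L$ is the primitive length of a strictly gliding closed geodesic. This geodesic is non-degenerate by Theorem \ref{nondeg}. Theorem \ref{creeping} gives ordinary rays with lengths $L_n\to L$. Each $mL_n$ is a period of an ordinary ray, so it belongs to $\sing\sigma_\Omega$ by the previous paragraph. The singular support is closed, and therefore it contains $T$. Finally, $mL_n\ne T$ by Theorem \ref{periods}, so $T$ is not isolated.
\end{proof}

\begin{remark}
The boundary condition enters only through Theorem \ref{trace}. The conclusion therefore holds, on the same set of domains, for any boundary condition for which that theorem is valid.
\end{remark}

\noindent Since $\sigma_\Omega$ depends only on the eigenvalues, we obtain the following inverse result.

\begin{corollary}
There is a negligible set $\mathcal N\subset\cS$ with the following property. If $f,g\in\cS\setminus\mathcal N$ and the domains $\Omega_f$, $\Omega_g$ have the same Dirichlet spectrum, then their reflecting rays have the same set of periods, and so do their closed gliding geodesics.
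\end{corollary}

\begin{proof}
By Theorem \ref{main}, these two sets consist respectively of the isolated and of the non-isolated points of $\sing\sigma_\Omega\cap(0,\infty)$.
\end{proof}

\end{document}
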